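\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}

\newcommand{\opt}{\operatorname{opt}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Testing colorability with nearly optimal bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a graph or hypergraph is $\eps$-far from being $k$-colorable, then a random set of $\mathrm{poly}(1/\eps)$ vertices is likely to witness this. It is natural to ask for the correct polynomial, both for the number of sampled vertices and for the number of inspected pairs. We show that $\tilde O(1/\eps)$ vertices suffice, for all $k$ simultaneously, and that the sample is even $\Omega(\eps)$-far from being $k$-colorable. This answers a question of Gishboliner and Shapira and proves a conjecture of Bogdanov and Li. We then show that bipartiteness of dense graphs can be tested with $\tilde O(\eps^{-3/2})$ queries, matching the 2004 lower bound of Bogdanov and Trevisan up to logarithmic factors.
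\end{abstract}

\section{Introduction}\label{sec:intro}

A removal lemma says that a hypergraph which is far from having some property must contain many small witnesses of this fact. Here an $N$-vertex $r$-uniform hypergraph ($r$-graph for short) is {\em $\eps$-far} from a property if at least $\eps N^r$ edges have to be changed in order to satisfy it. Every such statement yields a property tester, which samples some vertices and looks for a witness. The general bounds are enormous, so much work has gone into deciding when they can be made polynomial in $1/\eps$. For the property of being $F$-free, Alon \cite{Alon} (for $r=2$) and Gishboliner and Shapira \cite{GS1} (for all $r$) proved that this happens exactly when $F$ is $r$-partite. Once a removal lemma is known to be polynomial, the next problem is to find the polynomial. In this paper we do so, up to logarithmic factors, for colorability.

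An $r$-graph is {\em $k$-colorable} if its vertices can be colored with $k$ colors so that no edge is monochromatic. The removal lemma for this property of graphs was proved by Bollob\'as, Erd\H{o}s, Simonovits and Szemer\'edi \cite{BESS} for $k=2$ and by R\"odl and Duke \cite{RD} for all $k$. Polynomial bounds were first obtained by Goldreich, Goldwasser and Ron \cite{GGR}, in the paper that started graph property testing. Alon and Krivelevich \cite{AK} showed that $\Omega(1/\eps)$ vertices are necessary, that $O(k\log k/\eps^2)$ suffice, and that $\tilde O(1/\eps)$ suffice when $k=2$. Hypergraphs were treated in \cite{AS,CS}. Sohler \cite{Sohler} obtained the bound $\tilde O(1/\eps)$ for fixed $k$ and $r$, and Blais and Seth \cite{BS1,BS2} improved the dependence on these parameters to $\tilde O(kr^3/\eps)$. For graphs, $k$ can be of order $1/\eps$, in which case this bound is quadratic. Bounds which are logarithmic in $k$ are also known, but with larger powers of $1/\eps$ \cite{AIM,BHHS,FR}. In their survey, Gishboliner and Shapira \cite{GS2} posed the problem of finding the optimal sample size, and asked whether $\mathrm{polylog}(k)\cdot\tilde O(1/\eps)$ vertices are enough.

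We give a positive answer in a strong form. A {\em sample of size $s$} is a sequence $S=(v_1,\dots,v_s)$ of independent uniformly random vertices. We write $G[S]$ for the $r$-graph on $[s]$ in which $\{i_1,\dots,i_r\}$ is an edge whenever $\{v_{i_1},\dots,v_{i_r}\}$ is an edge of $G$. Note that if $G$ is $k$-colorable then so is $G[S]$. Throughout, $0<\eps<1/2$.

\begin{theorem}\label{thm:sample}
For every $r\geq 2$ there is $C_r$ such that the following holds for all $k\geq 2$ and all $\eps$. If an $r$-graph $G$ is $\eps$-far from being $k$-colorable, and $S$ is a sample of size $s\geq C_r\,\eps^{-1}\log^3(1/\eps)$, then $G[S]$ is $\frac{\eps}{4}$-far from being $k$-colorable with probability at least $1-1/s$.
\end{theorem}

A tester need not read all of its sample, and so the number of {\em queries}, that is, of adjacency-matrix entries inspected, is a finer measure of its cost. The basic case is bipartiteness of graphs. Reading the whole sample of \cite{AK} takes $\tilde O(\eps^{-2})$ queries. Bogdanov and Trevisan \cite{BT} proved that non-adaptive testers need $\Omega(\eps^{-2})$ queries and that adaptive ones need $\Omega(\eps^{-3/2})$. Gonen and Ron \cite{GoR} achieved $\tilde O(\eps^{-3/2})$ for graphs whose degrees are $O(\eps N)$. Bogdanov and Li \cite{BL} conjectured that if a graph is $\eps$-far from being bipartite then a sample of size $\tilde O(1/\eps)$ is $\tilde\Omega(\eps)$-far, and showed that this would give a tester making $O(\eps^{-c})$ queries for some $c<2$. Their conjecture follows from the case $k=r=2$ of Theorem \ref{thm:sample}. Our second result shows that the right exponent is $3/2$.

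\begin{theorem}\label{thm:query}
There is a randomized algorithm which makes $O(\eps^{-3/2}\log^{8}(1/\eps))$ queries to the adjacency matrix of a graph $G$, always accepts if $G$ is bipartite, and rejects with probability at least $2/3$ if $G$ is $\eps$-far from being bipartite.
\end{theorem}

By the lower bounds of \cite{AK,BT}, both theorems are tight up to a power of $\log(1/\eps)$. We do not know if these logarithmic factors are needed. We also note that our methods say nothing about the size of the bounds in the non-polynomial cases of \cite{Alon,GS1}.

Before turning to the proofs, let us introduce a more general setting. A {\em constraint system of arity $r$} is a triple $\Phi=(V,\Sigma,c)$, where $V$ and $\Sigma$ are finite sets with $|\Sigma|\geq 2$, and $c:(V\times\Sigma)^r\to[0,1]$ is a symmetric function which vanishes whenever two of its arguments contain the same vertex. Put
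\[
\opt(\Phi)=\min_{\sigma:V\to\Sigma}\E\, c\big((u_1,\sigma(u_1)),\dots,(u_r,\sigma(u_r))\big),
\]
where $u_1,\dots,u_r$ are independent and uniform in $V$. For $S=(v_1,\dots,v_s)\in V^s$ and $\tau\in\Sigma^s$, let $\val_S(\tau)$ be the average of $c((v_i,\tau_i)_{i\in I})$ over all $I\in\binom{[s]}{r}$, and let $\opt(S)=\min_\tau\val_S(\tau)$.

\begin{lemma}\label{lem:sampling}
For every $r\geq2$ there is $C=C(r)$ such that the following holds. Let $\Phi$ be a constraint system of arity $r$ with $|\Sigma|=k$, let $0<\eta\leq1$, and let $S$ be a sample of size $s\geq r$. Then with probability at least $1-1/s$,
\[
\opt(\Phi)\leq(1+\eta)\opt(S)+\frac{C\log^3(sk)}{\eta^3 s}.
\]
\end{lemma}

To prove this, we let the sample grow forever, giving each new vertex its best label. Greedy extension is an old idea in this area \cite{GGR,MS}. The new point is that one step of it is nearly lossless for {\em every} labeling of the current sample. We show this by a sample compression argument in the sense of Littlestone and Warmuth \cite{LW}, applied separately to each possible cost of the new vertex.

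The other two lemmas concern graphs. For a graph $H$ and $x\in\{-1,0,1\}^{V(H)}$, put
\[
\beta_H(x)=\sum_{uv\in E(H)}|x_u+x_v|,\qquad |x|=\sum_u|x_u|.
\]
The quantity $\beta_H$ is the one used by Trevisan \cite{Trevisan} in his spectral algorithm for the maximum cut. Call $U\subseteq V(H)$ {\em $\lambda$-robust} if $\beta_{H[U]}(x)\geq\lambda|x|$ for all $x\in\{-1,0,1\}^U$. Informally, no part of $H[U]$ can be cheaply cut off and made bipartite.

\begin{lemma}\label{lem:robust}
There is an absolute constant $C\geq 1$ for which the following holds. Put $J=\lceil\log_2(1/\eps)\rceil$, and for $0\leq j<J$ put
\[
n_j=\Big\lceil\frac{CJ^3}{2^j\eps}\Big\rceil,\qquad m_j=\frac{n_j}{40J2^j}.
\]
If a graph $G$ is $\eps$-far from being bipartite, then there is $0\leq j<J$ such that, for a sample $S$ of size $n_j$, the graph $G[S]$ has a $1$-robust set of size at least $m_j$ with probability at least $0.9$.
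\end{lemma}

\begin{lemma}\label{lem:walk}
There is a randomized algorithm which, given $n\geq2$, $0<m\leq n$ and query access to an $n$-vertex graph $H$, makes $O(n^3m^{-3/2}\sqrt{\log n})$ queries. If $H$ has a $1$-robust set of size at least $m$, then it finds an odd cycle with probability at least $0.9$.
\end{lemma}

Like the tester of Goldreich and Ron \cite{GR} for bounded-degree graphs, this algorithm looks for a vertex which random walks reach with both parities. Here, however, a single walk may use up most of the query budget, so we have to use every vertex along each walk. We control the resulting dependencies through the Green's function of the signed walk.

The lemmas are proved in Section \ref{sec:proofs}. Let us first deduce the two theorems from them.

\begin{proof}[Proof of Theorem \ref{thm:sample}]
A random $k$-coloring of $G$ leaves at most $N^r/k$ monochromatic edges in expectation, so $k\leq1/\eps$. Let $\Sigma=[k]$, and let $c$ equal $1$ if its $r$ vertices form an edge and its $r$ labels agree, and $0$ otherwise. Then $\opt(\Phi)\geq r!\,\eps$. Apply Lemma \ref{lem:sampling} with $\eta=1$. If $C_r$ is large enough, then the error term is at most $\eps/3$, and $s\geq2r^2$. So with probability at least $1-1/s$ we have $\opt(S)\geq r!\,\eps/3$. In this case every $k$-coloring of $G[S]$ has at least $\binom sr r!\,\eps/3\geq\eps s^r/4$ monochromatic edges.
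\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:query}]
For each $0\leq j<J$, draw a sample $S$ of size $n_j$ and run the algorithm of Lemma \ref{lem:walk} on $G[S]$ with $m=m_j$. Reject if an odd cycle is found. A bipartite graph is never rejected. By Lemmas \ref{lem:robust} and \ref{lem:walk}, a graph which is $\eps$-far from being bipartite is rejected with probability at least $0.8$. A query to $G[S]$ costs at most one query to $G$. Moreover,
\[
n_j^3m_j^{-3/2}=(40J2^jn_j)^{3/2}=O(J^6\eps^{-3/2})
\]
and $\log n_j=O(J)$. So the total number of queries is $O(J^{7.5}\eps^{-3/2})$.
\end{proof}

\section{Proofs of Lemmas \ref{lem:sampling}, \ref{lem:robust} and \ref{lem:walk}}\label{sec:proofs}

We begin with some notation for Lemma \ref{lem:sampling}. Fix a constraint system $\Phi=(V,\Sigma,c)$ of arity $r$ with $|\Sigma|=k$, and let $\mu$ be the uniform measure on $V$. For $S=(v_1,\dots,v_n)$, let $\mu_S$ be the distribution of $v_i$ for a uniformly random $i\in[n]$. For $\tau\in\Sigma^n$ and $u\in V$, define
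\[
h_\tau(u)=\min_{a\in\Sigma}\E_I\, c\big((u,a),(v_i,\tau_i)_{i\in I}\big),
\]
where $I$ is uniform in $\binom{[n]}{r-1}$. This is the cost of adding $u$ to the labeled sample. For $u=v_i$ we may take $a=\tau_i$, and the terms with $i\in I$ vanish. Hence
\begin{equation}\label{eq:insample}
\E_{\mu_S}h_\tau\leq\frac{n-r+1}{n}\val_S(\tau)\leq\val_S(\tau).
\end{equation}
The following claim says that a fresh vertex does almost as well as the vertices of the sample, even though $\tau$ may depend on $S$ arbitrarily.

\begin{claim}\label{claim:step}
Let $n\geq r$ and $0<\alpha\leq1$, and put $L=\log(nk)$. With probability at least $1-n^{-3}$, a sample $S$ of size $n$ satisfies
\[
\E_\mu h_\tau\leq(1+15\alpha)\val_S(\tau)+\frac{400rL^3}{\alpha^3n}\qquad\text{for all }\tau\in\Sigma^n.
\]
\end{claim}

\begin{proof}
Put $\Theta=12L/\alpha^2$. A {\em pattern of length $T$} is a list of pairs $(I_t,\varphi_t)$, $1\leq t\leq T$, where $I_t\in\binom{[n]}{r-1}$ and $\varphi_t:I_t\to\Sigma$. There are at most $(nk)^{(r-1)T}$ such patterns. Together with $S$, a pattern defines the set
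\[
R=\Big\{u\in V:\ \sum_{t=1}^Tc\big((u,a),(v_i,\varphi_t(i))_{i\in I_t}\big)\geq\Theta\ \text{ for all }a\in\Sigma\Big\}.
\]
We first show that with probability at least $1-n^{-3}$, every pattern of every length $T\geq1$ satisfies
\begin{equation}\label{eq:pattern}
\mu(R)\leq(1+\alpha)\mu_S(R)+\frac{6rTL}{\alpha n}.
\end{equation}
Fix a pattern, and condition on the $v_i$ with $i\in\bigcup_tI_t$. This determines $R$. There are $n'\geq n-(r-1)T$ other indices, and the number $Y$ of those with $v_i\in R$ has distribution $\mathrm{Bin}(n',\mu(R))$. Therefore
\[
\E(1+\alpha)^{-Y}\leq\exp\Big(-\frac{\alpha}{1+\alpha}n'\mu(R)\Big).
\]
Put $z=(r+3)TL$. By Markov's inequality and $\log(1+\alpha)\leq\alpha$, with probability at least $1-e^{-z}$ we have $\frac{\alpha}{1+\alpha}n'\mu(R)\leq\alpha Y+z$. In that case
\[
n\mu(R)\leq(1+\alpha)Y+2z/\alpha+(r-1)T,
\]
which implies \eqref{eq:pattern}. The total failure probability is at most $\sum_{T\geq1}(nk)^{-4T}\leq n^{-3}$.

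Now fix $S$ for which \eqref{eq:pattern} always holds, fix $\tau$, and write $h=h_\tau$. Given $0<\delta\leq1$, put $T=\lceil\Theta/\delta\rceil$, so that $\Theta\leq T\delta\leq(1+\alpha)\Theta$. Choose $I_1,\dots,I_T$ independently and uniformly, and let $\varphi_t$ be the restriction of $\tau$ to $I_t$. For fixed $u$ and $a$, the sum in the definition of $R$ is then a sum of independent variables in $[0,1]$. The Chernoff bounds give the following.
\begin{itemize}
\item If $h(u)\geq(1+\alpha)\delta$, then for every $a$ the sum has mean at least $(1+\alpha)\Theta$. So $\P[u\notin R]\leq ke^{-\alpha^2\Theta/4}\leq1/n$.
\item If $h(u)\leq\delta/(1+\alpha)^2$, then for some $a$ the sum has mean at most $\Theta/(1+\alpha)$. So $\P[u\in R]\leq e^{-\alpha^2\Theta/6}\leq1/n$.
\end{itemize}
Averaging \eqref{eq:pattern} over this random pattern, and using $T\leq24L/(\alpha^2\delta)$, we get
\[
\mu\{h\geq(1+\alpha)\delta\}\leq(1+\alpha)\,\mu_S\{h>\delta/(1+\alpha)^2\}+\frac{150rL^2}{\alpha^3\delta n}.
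\]
Integrate this over $1/n\leq\delta\leq1$. As $0\leq h\leq1$, the result is
\[
\frac{\E_\mu h}{1+\alpha}-\frac1n\leq(1+\alpha)^3\,\E_{\mu_S}h+\frac{150rL^3}{\alpha^3n}.
\]
The claim follows from \eqref{eq:insample} and $(1+\alpha)^4\leq1+15\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sampling}]
Extend $S$ to an infinite sequence $v_1,v_2,\dots$ of independent uniform vertices. Write $S_n=(v_1,\dots,v_n)$ and $o_n=\opt(S_n)$. For $n\geq s$, put
\[
\alpha_n=\frac{\eta}{200r}\Big(\frac sn\Big)^{1/4},\qquad e_n=\frac{400r\log^3(nk)}{\alpha_n^3n},
\]
and let $\mathcal B_n$ be the event that $S_n$ violates the conclusion of Claim \ref{claim:step} with $\alpha=\alpha_n$.

Take an optimal labeling $\tau$ of $S_n$, and give $v_{n+1}$ its best label. A fraction $\frac r{n+1}$ of the $r$-subsets of $[n+1]$ contain $n+1$, so
\[
o_{n+1}\leq\Big(1-\frac r{n+1}\Big)o_n+\frac r{n+1}h_\tau(v_{n+1}).
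\]
Using $h_\tau\leq1$ on $\mathcal B_n$, we obtain
\begin{equation}\label{eq:recursion}
\E[o_{n+1}\mid S_n]\leq\Big(1+\frac{15r\alpha_n}{n}\Big)o_n+\frac rn\big(e_n+\mathbf 1_{\mathcal B_n}\big).
\end{equation}
Since $s^{1/4}\sum_{n\geq s}n^{-5/4}\leq5$, the product of the factors $1+15r\alpha_n/n$ over all $n\geq s$ is at most $e^{3\eta/8}\leq1+\eta$. Also,
\[
\sum_{n\geq s}\frac rne_n=O_r\Big(\frac1{\eta^3s^{3/4}}\sum_{n\geq s}\frac{\log^3(nk)}{n^{5/4}}\Big)=O_r\Big(\frac{\log^3(sk)}{\eta^3s}\Big).
\]
The variable $Y=\sum_{n\geq s}\frac rn\P[\mathcal B_n\mid S_s]$ has mean at most $r\sum_{n\geq s}n^{-4}\leq r/s^2$. So $Y\leq r/s$ with probability at least $1-1/s$. Fix $S_s$ with this property. Iterating \eqref{eq:recursion} shows that for all $n\geq s$,
\begin{equation}\label{eq:limit}
\E[o_n\mid S_s]\leq(1+\eta)o_s+O_r\Big(\frac{\log^3(sk)}{\eta^3s}\Big).
\end{equation}

It remains to compare $o_n$ with $\opt(\Phi)$. Given an optimal labeling $\tau$ of $S_n$, define a random $\sigma:V\to\Sigma$ as follows. Independently for each $v$ occurring in $S_n$, choose a uniform index $i$ with $v_i=v$, and put $\sigma(v)=\tau_i$. Label the other vertices arbitrarily. As $c$ vanishes on tuples with a repeated vertex, the expected cost of $\sigma$ on $r$ independent vertices drawn from $\mu_{S_n}$ is
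\[
n^{-r}\sum_{i_1,\dots,i_r\in[n]}c\big((v_{i_1},\tau_{i_1}),\dots,(v_{i_r},\tau_{i_r})\big)\leq o_n.
\]
Hence $\opt(\Phi)\leq o_n+r\|\mu_{S_n}-\mu\|_1$. Since $V$ is finite, the conditional expectation of the last term tends to $0$. Letting $n\to\infty$ in \eqref{eq:limit} completes the proof.
\end{proof}

We now move on to Lemma \ref{lem:robust}. The next claim is our way of finding robust sets.

\begin{claim}\label{claim:peel}
For every graph $H$ and every $\lambda>0$, there is $x\in\{-1,0,1\}^{V(H)}$ such that $\beta_H(x)\leq\lambda|x|$ and the set $\{u:x_u=0\}$ is $\lambda$-robust.
\end{claim}

\begin{proof}
Choose $x$ minimizing $\beta_H(x)-\lambda|x|$. Comparing with the zero vector gives the first assertion. Let $U$ be the zero set of $x$, and let $y\in\{-1,0,1\}^U$, extended by zeros. Checking each edge separately shows that
\[
\tfrac12\big(\beta_H(x+y)+\beta_H(x-y)\big)=\beta_H(x)+\beta_{H[U]}(y).
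\]
By the minimality of $x$, the left-hand side is at least $\beta_H(x)+\lambda|y|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:robust}]
Let $N=|V(G)|$. We first find a robust set in $G$ itself. Put $\rho_j=2^j\eps$ and $U_{-1}=V(G)$. For $j=0,\dots,J$, apply Claim \ref{claim:peel} to $G[U_{j-1}]$ with $\lambda=\rho_jN$. Let $x^{(j)}$ be the resulting vector and $U_j\subseteq U_{j-1}$ its zero set. A $\lambda$-robust set induces a graph of minimum degree at least $\lambda$, and $\rho_J\geq1$, so $U_J=\emptyset$.

Consider $x=\sum_j\pm x^{(j)}$ with independent random signs. This is a $2$-coloring of $G$, so $\beta_G(x)\geq2\eps N^2$. An edge inside $U_{j-1}\setminus U_j$ contributes equally to $\beta_G(x)$ and to $\beta_{G[U_{j-1}]}(x^{(j)})$. An edge from $U_{j-1}\setminus U_j$ to $U_j$ contributes $1$ to the latter, and $1$ in expectation to the former. Therefore
\[
2\eps N^2\leq\sum_{j=0}^J\beta_{G[U_{j-1}]}(x^{(j)})\leq\eps N^2+2N\sum_{j=0}^{J-1}\rho_j|U_j|.
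\]
So there is $0\leq j<J$ with $\rho_j|U_j|\geq\eps N/(2J)$. Write $U=U_j$, $n=n_j$, $\gamma=|U|/N$ and $p=\rho_j/\gamma$. Then
\[
\gamma\geq\frac1{2J2^j}\qquad\text{and}\qquad\gamma pn\geq CJ^3,
\]
and $U$ is $p|U|$-robust. In particular, $p<1$ and $|U|\geq2$.

Next we express this robustness as a constraint system $\Phi$ on $U$ with $\Sigma=\{-1,0,1\}$. For $u\neq v$, let
\[
c\big((u,a),(v,b)\big)=\tfrac14\Big(\mathbf 1_{uv\in E(G)}\,|a+b|+p\,(2-|a|-|b|)\Big).
\]
The cost of $y\in\Sigma^U$ is
\[
\frac{\beta_{G[U]}(y)+p(|U|-1)(|U|-|y|)}{2|U|^2}\geq\frac{p(|U|-1)}{2|U|}\geq\frac p4.
\]
Thus $\opt(\Phi)\geq p/4$.

Let $S=(v_1,\dots,v_n)$ be a sample from $V(G)$, let $W=\{i:v_i\in U\}$, and let $s=|W|$. As $\gamma n\geq C$, we have $s\geq\gamma n/2$ with probability at least $0.95$, provided that $C$ is large. Condition on such a set $W$. Then $S'=(v_i)_{i\in W}$ is a sample from $U$, and
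\[
ps\geq CJ^3/2,\qquad\log(3s)\leq\log(3n)=O(J+\log C).
\]
So if $C$ is large enough, then the error term in Lemma \ref{lem:sampling}, applied with $\eta=1$, is at most $p/8$. Hence $\opt(S')\geq p/16$ with probability at least $1-1/s\geq0.95$. Assume that this holds.

Finally, apply Claim \ref{claim:peel} with $\lambda=1$ to the subgraph $H$ of $G[S]$ induced by $W$. This gives $y\in\Sigma^W$ with $\beta_H(y)\leq s$ whose zero set $K$ is $1$-robust. Then
\[
\frac p{16}\leq\val_{S'}(y)\leq\frac{\beta_H(y)+p(s-1)|K|}{4\binom s2}\leq\frac1{2(s-1)}+\frac{p|K|}{2s}.
\]
Since $p(s-1)\geq40$ for large $C$, we conclude that $|K|\geq s/10\geq\gamma n/20\geq m_j$.
\end{proof}

It remains to prove Lemma \ref{lem:walk}. For the rest of the paper, $H$ is a graph on $[n]$ and $K$ is a $1$-robust set in $H$. For $g\in\mathbb R^n$, put
\[
\mathcal E(g)=\sum_{uv\in E(H)}(g_u+g_v)^2.
\]
The next claim is a Cheeger-type inequality, proved by threshold rounding as in \cite{Trevisan}. No bound on the degrees is available. Instead, we use the fact that $b$ vertices of a simple graph span at most $\binom b2$ edges.

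\begin{claim}\label{claim:energy}
For $g\in\mathbb R^n$ and $t>0$, let $\nu(t)=|\{u\in K:|g_u|\geq t\}|$. Then $\mathcal E(g)\geq2^{-14}\,t^2\sqrt{\nu(t)}$.
\end{claim}

\begin{proof}
We may assume that $g$ is not identically zero on $K$, that $t$ maximizes $t^4\nu(t)$, and, after scaling, that $t=1$. Put $a=\nu(1)\geq1$ and $\theta=2^{-11}a^{-1/2}$. By maximality, $\nu(1/4)\leq256a$. Call an edge $uv$ of $H[K]$ {\em short} if $|g_u+g_v|<\theta$, and {\em long} otherwise.

For $\xi>0$, define $x^\xi\in\{-1,0,1\}^K$ by $x^\xi_u=\operatorname{sign}(g_u)\mathbf 1_{|g_u|\geq\xi}$. This rounding is odd and monotone, and its integral over $\xi$ is $g_u$. Hence
\begin{equation}\label{eq:coarea}
\int_0^\infty|x^\xi_u+x^\xi_v|\,d\xi=|g_u+g_v|.
\end{equation}
Let $1/2\leq\xi\leq1$. Robustness gives $\beta_{H[K]}(x^\xi)\geq|x^\xi|\geq a$. Let $b(\xi)$ be the number of $u\in K$ with $\big||g_u|-\xi\big|<\theta$. If a short edge $uv$ contributes to $\beta_{H[K]}(x^\xi)$, then exactly one of $\xi,-\xi$ lies between $g_u$ and $-g_v$. So it contributes $1$, and both of its ends are counted by $b(\xi)$. The short edges thus contribute at most $b(\xi)^2/2$ in total.

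Now $\int_{1/2}^1b(\xi)\,d\xi\leq2\theta\,\nu(1/4)\leq\sqrt a/4$. Hence $b(\xi)\leq\sqrt a$ on a subset of $[1/2,1]$ of measure at least $1/4$. For each $\xi$ in this subset, the long edges contribute at least $a/2$. By \eqref{eq:coarea},
\[
\frac a8\leq\sum_{uv\text{ long}}|g_u+g_v|\leq\frac{\mathcal E(g)}{\theta},
\]
as required.
\end{proof}

Let $A$ be the adjacency matrix of $H$, and let $D$ be the diagonal matrix of its degrees. For $q>0$, define the symmetric positive definite matrices
\[
\Gamma^+=(qI+D-A)^{-1},\qquad\Gamma^-=(qI+D+A)^{-1},
\]
and put $B=2^{28}(1+\log n)$.

\begin{claim}\label{claim:green}
For every $q>0$ and $w\in[n]$, we have $\sum_{u\in K}\Gamma^-(w,u)^2\leq B$.
\end{claim}

\begin{proof}
Let $f$ be the column of $\Gamma^-$ indexed by $w$. For $t>0$, let $g$ be obtained by truncating each entry of $f$ to the interval $[-t,t]$. Truncation is odd, monotone and $1$-Lipschitz. So $(g_u+g_v)(f_u+f_v)\geq(g_u+g_v)^2$ and $g_uf_u\geq0$ for all $u,v$. It follows that
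\[
\mathcal E(g)\leq g^{\mathsf T}(qI+D+A)f=g_w\leq t.
\]
By Claim \ref{claim:energy}, at most $2^{28}/t^2$ vertices $u\in K$ have $|f_u|\geq t$. Hence the $i$-th largest of the numbers $f_u^2$, $u\in K$, is at most $2^{28}/i$. Summing over $i\leq n$ proves the claim.
\end{proof}

We now describe the random walk. A {\em $q$-walk from $v$} starts at $v$ with sign $+1$. In each round it stops with probability $q/(n+q)$. Otherwise it picks a uniform vertex of $H$ and queries whether this vertex is adjacent to its current position. If so, it moves there and changes its sign, and if not, it stays put. The expected number of queries is $n/q$.

A {\em trial at $v$} consists of two independent $q$-walks from $v$. It {\em succeeds} if some vertex is visited with both signs, whether by the same walk or by different ones. In that case the traversed edges contain a closed walk of odd length, and hence an odd cycle.

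\begin{claim}\label{claim:trial}
For all but at most $16Bq^2n^2$ vertices $v\in K$, a trial at $v$ succeeds with probability at least $1/16$.
\end{claim}

\begin{proof}
We use a second moment argument of a kind that is familiar from the study of intersections of random walks; see for example \cite{PSSS}. Let $U$ be the set of vertices in $K$ at which the success probability is less than $1/16$, and assume that $U\neq\emptyset$. Choose $v\in U$ maximizing $\sum_{w\in U}\Gamma^+(v,w)^2$, and let $M$ be this maximum. The all-ones vector is an eigenvector of $\Gamma^+$ with eigenvalue $1/q$, and all other eigenvalues are positive. So $\sum_{w,w'\in U}\Gamma^+(w,w')\geq|U|^2/(qn)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:M}
M\geq\frac1{|U|}\sum_{w,w'\in U}\Gamma^+(w,w')^2\geq\frac{|U|}{q^2n^2}.
\end{equation}
It is therefore enough to show that $M\leq16B$.

Consider a $q$-walk from $v$. Let $X_t$ and $\sigma_t$ be its position and its sign at the times $t=0,1,\dots$ before it stops, and put
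\[
\ell^+(w)=\frac1{n+q}\sum_t\mathbf 1_{X_t=w},\qquad\ell^-(w)=\frac1{n+q}\sum_t\sigma_t\mathbf 1_{X_t=w}.
\]
Let $P^\pm=(nI-D\pm A)/(n+q)$. Then $P^+$ is the substochastic transition matrix of the walk, and $P^-$ is the same matrix with each transition weighted by its change of sign. We have $\frac1{n+q}\sum_{t\geq0}(P^\pm)^t=\Gamma^\pm$, and in particular $\E\,\ell^+(w)=\Gamma^+(v,w)$. We also claim that
\begin{equation}\label{eq:twopoint}
\big|\E[\ell^\pm(w)\ell^\pm(w')]\big|\leq\big(\Gamma^+(v,w)+\Gamma^+(v,w')\big)\,\big|\Gamma^\pm(w,w')\big|.
\end{equation}
To see this, expand the product as a sum over pairs of times $t,t'$. The product $\sigma_t\sigma_{t'}$ depends only on the moves made between these two times. So by the Markov property, the terms with $t\leq t'$ have total expectation $\Gamma^+(v,w)\Gamma^\pm(w,w')$. Likewise, those with $t'\leq t$ have total expectation $\Gamma^+(v,w')\Gamma^\pm(w,w')$. The terms with $t=t'$ have been counted twice. They vanish unless $w=w'$, in which case both they and the whole expectation are non-negative. This proves \eqref{eq:twopoint}.

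Now let $\ell_1^\pm$ and $\ell_2^\pm$ correspond to the two walks of a trial at $v$, and put
\[
Z^\pm=\sum_{w\in U}\ell_1^\pm(w)\,\ell_2^\pm(w).
\]
Then $\E Z^+=M$. By independence and \eqref{eq:twopoint},
\[
\E(Z^\pm)^2=\sum_{w,w'\in U}\big(\E[\ell^\pm(w)\ell^\pm(w')]\big)^2\leq4\sum_{w\in U}\Gamma^+(v,w)^2\sum_{w'\in U}\Gamma^\pm(w,w')^2.
\]
The choice of $v$ gives $\E(Z^+)^2\leq4M^2$, and Claim \ref{claim:green} gives $\E(Z^-)^2\leq4MB$. If the trial fails, then each vertex is visited with at most one sign, and so $Z^+=Z^-$. As $v\in U$, we get
\[
M=\E Z^+\leq\E|Z^-|+\E[Z^+\mathbf 1_{\text{success}}]\leq2\sqrt{MB}+2M\sqrt{1/16}.
\]
Hence $M\leq16B$, and the claim follows from \eqref{eq:M}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:walk}]
Put $q=\frac1n\sqrt{m/(32B)}$. The algorithm performs $\lceil100n/m\rceil$ independent trials, each at a uniformly random vertex. The expected number of queries is
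\[
Q=\Big\lceil\frac{100n}m\Big\rceil\cdot\frac{2n}q=O\big(n^3m^{-3/2}\sqrt{\log n}\big).
\]
The algorithm gives up if it is about to exceed $20Q$ queries, which happens with probability at most $0.05$.

Suppose that $H$ has a $1$-robust set $K$ with $|K|\geq m$. Since $16Bq^2n^2=m/2$, Claim \ref{claim:trial} shows that there are at least $m/2$ vertices at which a trial succeeds with probability at least $1/16$. So each trial of the algorithm succeeds with probability at least $m/(32n)$, and the probability that all of them fail is at most $e^{-3}<0.05$. Therefore an odd cycle is found with probability at least $0.9$.
\end{proof}

\end{document}
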